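# Invariant Laplacians on Julia sets of Belyi maps: from the basilica to Sierpiński carpets

Claude

*Autonomous unpublished manuscript*

**Abstract.** Rogers and Teplyaev constructed a dynamically invariant Dirichlet form on the Julia set of $z^2-1$, a hyperbolic map with three postcritical points. We study all such rational maps. We prove existence and uniqueness under a condition on the growth of effective resistances, and we determine the spectral dimension. When the Julia set is a Sierpiński carpet the condition is also necessary, and it holds whenever there is only one attracting cycle. No symmetry is assumed. We also exhibit a carpet Julia set with no invariant form.

## 1. Introduction

A *form* on a compact connected set $X$ will mean a local resistance form whose resistance metric induces the given topology. Explicitly, it is a nonnegative quadratic form $\mathcal E$ on a dense subspace $\mathcal F\subset C(X)$ such that:

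- its kernel is the constants, and $\mathcal F/\mathbb R$ is complete;
- $\{u:\mathcal E(u)\le1\}$ is equicontinuous;
- if $u\in\mathcal F$, then $\bar u=(u\vee0)\wedge1\in\mathcal F$ and $\mathcal E(\bar u)\le\mathcal E(u)$;
- $\mathcal E(u,v)=0$ when $u,v$ have disjoint supports.

For any finite measure of full support this is a strongly local regular Dirichlet form [K1], so it defines a Laplacian and a diffusion.

Let $f$ be a hyperbolic rational map with Julia set $J$, and put $f_*u(y)=\sum_{f(x)=y}u(x)$. A form on $J$ is *invariant with factor $r>0$* if, whenever $u\in C(J)$ is supported in an open set on which $f$ is injective,
$$u\in\mathcal F\iff f_*u\in\mathcal F,\qquad \mathcal E(u)=r\,\mathcal E(f_*u).$$

### Previous results

Rogers and Teplyaev [RT] proved that the basilica carries an invariant form, unique up to a scalar, with factor $\sqrt2$ and spectral dimension $4/3$. Further families were treated in [FS, ADS, SST, HQS]. The strongest existence and uniqueness theorem I know is that of Cao, Hassler, Qiu, Sandine and Strichartz [CHQSS], for the gasket Julia sets of Misiurewicz–Sierpiński maps. These constructions rest on finite ramification.

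For infinitely ramified self-similar carpets, the existence and uniqueness theorems [BB, KZ, BBKT, CQ, CQW] use symmetries. The recent uniqueness theorem [CCQ] drops rotations but retains reflections. Kigami [K2] gives a general construction conditional on "conductive homogeneity". I know of no earlier existence or uniqueness theorem for an invariant form on a carpet Julia set.

### New results

A *hyperbolic Belyi map* is a rational map $f$ of degree $d\ge2$ such that $P=\{0,1,\infty\}$ contains all critical values, $f(P)\subset P$, and every cycle in $P$ contains a critical point. The map $z^2-1$ is conjugate to one.

The *rate* of a cycle of period $q$ through $p\in P$ is $(\deg_pf^q)^{1/q}$. Let $\delta$ and $\Delta$ be the smallest and largest rates.

Choose a repelling fixed point $o$ and another preimage $o'$ of $o$. Let $G_0$ consist of three smooth arcs from $o$ to $o'$, disjoint except at their ends, with one point of $P$ in each face. Put $G_n=f^{-n}(G_0)$. As an abstract graph, $G_n$ is dual to the triangulation $f^{-n}(\hat{\mathbb R})$. Its vertex sets $V_n\subset J$ increase with $n$. Let $R_n$ be the largest effective resistance between two vertices, with unit resistance on each edge. Set
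$$\rho=\liminf R_n^{1/n},\qquad E_n(u)=\sum_{\text{edges }xy\text{ of }G_n}(u(x)-u(y))^2,\qquad \|u\|^2=\sup_n\rho^nE_n(u).$$

**Theorem 1.** Let $f$ be a hyperbolic Belyi map.

**(a)** If $\rho<\delta$, then $J$ carries an invariant form, unique up to a scalar.

**(b)** If $\mathcal E$ is any invariant form, then its factor is $\rho$, and
$$1<\rho\le\delta,\qquad R_n\asymp\rho^n,\qquad \mathcal F=\{u\in C(J):\|u\|<\infty\},\qquad \mathcal E(u)\asymp\|u\|^2.$$
For the measure of maximal entropy, the eigenvalue counting function satisfies, as $\Lambda\to\infty$,
$$N(\Lambda)\asymp\Lambda^{d_s/2},\qquad d_s=\frac{2\log d}{\log(d\rho)}.$$

**(c)** If $J$ is a Sierpiński carpet, then an invariant form exists if and only if $\rho<\delta$. Moreover, $\rho<\Delta$ for every such carpet.

**Corollary 2.** If $J$ is a carpet and $\delta=\Delta$, in particular if $f$ has only one attracting cycle, then $J$ carries a unique invariant form up to a scalar.

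Section 8 gives infinitely many examples and deduces the same conclusion for $z^2-1/(16z^2)$. It also gives a carpet with no invariant form.

The basilica has $\rho=\delta=\sqrt2$, and (b) gives $d_s=4/3$. Thus [RT] shows that (c) needs the carpet hypothesis. For non-carpets with $\rho=\delta$ we obtain only a less explicit criterion for existence, condition (Hom) below, and we make no uniqueness claim.

**Methods.** Comparing two multiplicative constants follows [KZ, K2]; see also [BK, PT]. The subtraction argument for uniqueness is from [BBKT]. The condition $\rho<\delta$ is analogous to Sabot's condition for finitely ramified fractals [Sa]. The main new step is Proposition 7, where the topology of the thrice-punctured sphere replaces reflection symmetry.

## 2. Geometry

Unless indicated otherwise, constants $c,C$ depend only on $f$, $G_0$ and the choices in this section.

Put $P_n=f^{-n}(P)$. We use the following standard facts [Mi]. The set $J$ is connected and locally connected and has zero area. Fatou orbits converge to cycles in $P$. Each Fatou component is a disc containing exactly one point $v\in\bigcup P_n$, and we call it $U_v$.

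Let $F_n(v)$ be the closed face of $G_n$ containing $v\in P_n$. It is a Jordan disc with $2\deg_vf^n$ edges.

Remove small round open discs about the points of $P$, with forward invariant union and with closures missing $J\cup G_0$. Call the remaining compact surface $S$. The surfaces $S_n=f^{-n}(S)$ decrease to $J$. Each retracts to $G_n$, and $\pi_1(S_n)\to\pi_1(S)$ is onto.

Measure lengths in the hyperbolic metric of $\hat{\mathbb C}\setminus P$. Homotopies of paths fix endpoints and, unless specified, take place in $S$. The *span* $|\alpha|$ of a path is the least length in its homotopy class. The *$n$-length* of a path $\alpha$ in $S_n$ is the length of $f^n\alpha$, and $\operatorname{dist}_n$ is the associated metric. Since $P_1\ne P$, the Schwarz–Pick lemma gives $\kappa<1$ such that length is at most $\kappa^n$ times $n$-length. In particular,
$$|\alpha|\le\kappa^n|f^n\alpha|.$$

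We record five facts.

**(G1)** Every point of $S_n$ is within $\operatorname{dist}_n$-distance $\operatorname{diam}S$ of $V_n$. The map $f^n$ is at most $C_a$-to-one on $\operatorname{dist}_n$-balls of radius $a$. A path $\alpha$ in $S_n$ with ends in $G_n$ and $|f^n\alpha|\le a$ is homotopic in $S_n$ to a path running over at most $C_a$ edges of $G_n$. The same holds with $G_{n+1}$ in place of $G_n$. All of this follows by lifting the case $n=0$.

**(G2)** A path $\alpha$ in $S$ with ends in $S_k$ is homotopic to a path in $S_k$ of $k$-length at most $C_k|\alpha|$. Indeed, the preimage of $S_k$ in the universal cover $\tilde S$ is connected, smoothly bounded and cocompact.

**(G3)** The cover $\tilde S$ retracts equivariantly onto the tree $\tilde G_0$, moving points a bounded distance. Each deck transformation $g\ne1$ has an axis in this tree. Hence there is a constant $b$ with these properties:

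- The $\langle g\rangle$-translates of any path from a point $z$ to $gz$ together pass within $b$ of every point of the axis of $g$.
- Given $x,y\in\tilde S$, there is $g\ne1$ with $x$ within $b$ of its axis and $gx$ within $b$ of $y$.

For the second property, extend a reduced edge path by boundedly many edges to a cyclically reduced loop. The tree also shows that a noncontractible loop traversed $N$ times has span at least $cN-C$.

A loop or deck transformation is *peripheral* if it is conjugate to a power, possibly trivial, of a boundary loop of $S$. A *peripheral axis* is a lift to $\tilde S$ of some $\partial F_0(p)$. These axes cover $\tilde G_0$.

**(G4)** If $g,g'$ are nontrivial peripheral elements with different axes, then one of $gg'$ and $gg'^{-1}$ is not peripheral. Indeed, $g,g'$ act on the upper half-plane $\mathbb H$ as parabolics with different fixed points. The two products therefore have traces $2\pm t$ with $t\neq0$.

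**(G5)** Let $\psi_1,\dots,\psi_{d^n}$ be the lifts through $f^n$ of the covering $\mathbb H\to\hat{\mathbb C}\setminus P$. For compact $K\subset\mathbb H$,
$$\sum_i\sup_K|\psi_i'|^2\longrightarrow0.$$
By the mean value inequality, the sum is at most $C_K\operatorname{area}(f^{-n}K')$ for a compact $K'\subset\hat{\mathbb C}\setminus P$. These sets accumulate only on $J$, which has zero area.

**Lemma 3.** If $b$ is large enough, a path running monotonically along $\partial F_n(v)$ has span at most $b$, unless $v\in P$ and the path makes a full turn.

*Proof.* For $p\in P$, fix a homotopy in $S$ from $\partial F_1(p)$ to $\partial F_0(p)$. For $v\in P_1\setminus P$, fix a contraction of $\partial F_1(v)$. Choose them with tracks of bounded length. Their lifts by $f^i$ have tracks of length at most $C\kappa^i$. They deform $\partial F_{i+1}(v)$ to $\partial F_i(v)$ if $v\in P_i$, and to a point otherwise. Concatenating, we deform $\partial F_n(v)$ to $\partial F_0(v)$ or to a point, with tracks of length at most $C/(1-\kappa)$. ∎

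Take $b$ larger also than $\operatorname{diam}S$ and the total length of $G_0$. Put $L=3b+3$.

## 3. Lengths attached to a form

A form has energy measures $\Gamma(u)$ of mass $\mathcal E(u)$. They are quadratic in $u$, depend locally on $u$, and satisfy [FOT, St]
$$\Gamma(u\vee v)=1_{\{u>v\}}\Gamma(u)+1_{\{u\le v\}}\Gamma(v).\tag{1}$$
The domain is an algebra containing partitions of unity. If $u_i\to u$ uniformly with bounded energies, weak compactness gives $u\in\mathcal F$ and $\Gamma(u)(A)\le\liminf\Gamma(u_i)(A)$ for Borel sets $A$.

Let $\nu$ be a finite measure on $X$, of mass $|\nu|$. Define
$$D_\nu(x,y)=\sup\{u(x)-u(y):\Gamma(u)\le\nu\},\qquad 
\ell_\nu(\gamma)=\sup\sum_i|u_i(\gamma(t_i))-u_i(\gamma(t_{i-1}))|.$$
The second supremum is over partitions and functions $u_i\in\mathcal F$ with $\Gamma(u_i)\le\nu$ near $\gamma[t_{i-1},t_i]$. The length $\ell_\nu$ is local, increases with $\nu$, and satisfies $\ell_{t^2\nu}=t\ell_\nu$. If $R$ is the resistance metric, then $D_\nu^2\le|\nu|R$, so $D_\nu$ is continuous.

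Call $\nu$ *full* if $D_\nu$ is a metric. A weighted sum of the energy measures of a countable separating family gives a full $\nu_0$ of mass one. Any measure can therefore be made full by adding arbitrarily little mass.

The next lemma is essentially standard [St, Sto].

**Lemma 4.**

1. Every locally $1$-Lipschitz function for $D_\nu$ lies in $\mathcal F$ and has $\Gamma(u)\le\nu$.
2. If $\nu$ is full, then $D_\nu$ is geodesic and $\ell_\nu$ is its length.
3. Given $\theta>0$ there is $\eta>0$ such that, whenever $|\nu|\le1$, any two $\eta$-close points are joined by a path $\gamma$ of diameter at most $\theta$ with $\ell_\nu(\gamma)\le\theta$.

*Proof.* The equicontinuous family $\{u:\Gamma(u)\le\nu\}$ is closed under maxima, minima and uniform limits. So it contains each $D_\nu(x,\cdot)$, and hence every $1$-Lipschitz function. Lipschitz extension and locality give (1).

Let $\nu$ be full. The distance from $x$ measured along $\varepsilon$-chains is locally $1$-Lipschitz, so by (1) it equals $D_\nu(x,\cdot)$. Thus approximate midpoints exist, and compactness gives geodesics. If $\Gamma(u)\le\nu$ near $x$, truncate $u-u(x)$ between $\pm(s-D_\nu(x,\cdot))^+$ for small $s$. The result has energy measure at most $\nu$ everywhere, so $u$ is $1$-Lipschitz near $x$. This proves (2).

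For (3), take a geodesic of $D_{\nu+\nu_0}$ and use $D_{\nu_0}\le D_{\nu+\nu_0}\le\sqrt{2R}$. ∎

We treat two kinds of sequence $(X_n,\mathcal E_n)$ together and call them *towers*:

- The *graph tower*: $X_n=G_n$, each edge is a unit interval, and $\mathcal E_n(u)=\int|u'|^2$.
- An *invariant tower*: $X_n=J$ and $\mathcal E_n=r^{-n}\mathcal E$, where $\mathcal E$ is invariant with factor $r$.

**The constants $c,C$ never depend on the tower.**

In both cases $V_0\subset X_n\subset S_n$, and the covering $f^k:X_{n+k}\to X_n$ locally identifies domains and energy measures. Let $f^{k*}\nu$ be the local pullback of $\nu$, of mass $d^k|\nu|$. Then
$$\ell_{f^{k*}\nu}(\gamma)=\ell_\nu(f^k\gamma).\tag{2}$$
If $\nu$ is a measure on $X_{n+k}$ and $\gamma_1,\dots,\gamma_{d^k}$ are the lifts of a path $\gamma$ in $X_n$, then
$$\sum_i\ell_\nu(\gamma_i)^2\le\ell_{f^k_*\nu}(\gamma)^2.\tag{3}$$
To see this, take a fine common partition and transplant test functions $u_i$ from the lifts to $\gamma$. If $\sum a_i^2=1$, then $\Gamma(\sum\pm a_iu_i)\le\sum\Gamma(u_i)\le f^k_*\nu$ locally. Hence $\sum a_i\ell_\nu(\gamma_i)\le\ell_{f^k_*\nu}(\gamma)$, which gives (3).

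On $G_n$, a weight $w\ge0$ on edges defines the measure $w^2dx$. Its mass is $\|w\|_2^2$, and it gives an edge path the length $\sum w(e)$. Conversely, given $\nu$, the weight $w(e)=\nu(\operatorname{int}e)^{1/2}$ satisfies $\|w\|_2^2\le|\nu|$ and $\ell_\nu(e)\le w(e)$.

## 4. Two constants

For a path $\alpha$ in $S$ with ends in $X_n$, let $\ell_\nu[\alpha]$ be the infimum of $\ell_\nu$ over homotopic paths in $X_n$. Call $\nu$ *admissible* if every path in $X_n$ of span at least $L$ has $\ell_\nu\ge1$. Define
$$H_n=\sup\{\ell_\nu[\alpha]^2:|\nu|=1,\ |\alpha|\le L\},\qquad M_n=\inf\{|\nu|:\nu\text{ admissible}\}.$$
For the graph tower we write $h_n$ and $m_n$.

Both constants are finite. A large multiple of a full measure is admissible. Finiteness of $h_n$ is clear. On $J$, (G1) and (G2) replace $\alpha$ by boundedly many very short paths with ends in $J$, and Lemma 4(3) applies to each.

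Subdividing paths gives
$$\ell_\nu[\alpha]\le C(1+|\alpha|)\sqrt{H_n|\nu|},\qquad\text{and}\qquad \ell_\nu(\gamma)\ge\lfloor|\gamma|/L\rfloor\ \text{ for admissible }\nu.\tag{4}$$
By (2) and (4),
$$M_{n+k}\le d^kM_n,\qquad M_nH_n\ge c.\tag{5}$$

**Lemma 5.** For each measure $\sigma$ on $G_k$ there is a measure $\sigma'$ on $X_{n+k}$ with $|\sigma'|\le CM_n|\sigma|$ and the following property. Let $\gamma$ be a path in $X_{n+k}$ with $|f^k\gamma|\ge L$, and extend its ends to $G_k$ by paths of $k$-length at most $L$. Then the extended path is homotopic to a path $\hat\gamma$ in $G_k$ with $\ell_\sigma(\hat\gamma)\le\ell_{\sigma'}(\gamma)$.

*Proof.* Take an admissible $\nu$ on $X_n$ with $|\nu|\le2M_n$. Lift $f^k\gamma$ to $\tilde S$. Cut it each time it first reaches distance $L$ from the previous cut, and merge the last incomplete piece with its predecessor. Each corresponding piece of $\gamma$ has $f^{k*}\nu$-length at least $1$ and stays within $\operatorname{dist}_k$-distance $2L$ of its initial point $x_i$.

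Join the cut points to $G_k$ by paths of $k$-length at most $L$. By (G1), each extended piece is homotopic to a path $\hat\gamma_i$ with boundedly many edges, lying in a $\operatorname{dist}_k$-ball $B(x_i,C_1)$. Thus $\ell_\sigma(\hat\gamma_i)^2\le C_2\sigma(B(x_i,C_1))$. The measure
$$d\sigma'(x)=C_2\,\sigma(B(x,C_1+3L))\,d(f^{k*}\nu)(x)$$
gives the required comparison. Its mass bound follows from Fubini's theorem and (G1). ∎

Fix $j$ with $\kappa^j\le1/10$.

**Lemma 6.** In every tower,
$$M_{n+k+j}\le Cm_kM_n,\qquad h_k\le C+CM_nH_{n+k},\tag{6}$$
$$H_{n+k}\le Ch_kH_n,\qquad m_{k+j}\le CH_nM_{n+k},\tag{7}$$
$$E_k(u)\le CH_n\,\mathcal E_{n+k}(u).\tag{8}$$

*Proof.* Pull an admissible measure on $G_k$ back to $G_{k+j}$. It gives length at least $1$ to all paths of span at least $L/10$. Apply Lemma 5 to it. If $|\gamma|\ge L$, then $|\hat\gamma|\ge8L/10$. This proves the first inequality in (6).

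For the second, take $\sigma$ on $G_k$ and a path $\alpha$ with ends in $G_k$ and $|\alpha|\le L$. Extend its ends to $X_{n+k}$ by paths of $k$-length at most $L$. By (4), the result has a representative $\gamma$ with $\ell_{\sigma'}(\gamma)^2\le CH_{n+k}M_n|\sigma|$. If $|f^k\gamma|\ge L$, use Lemma 5. Otherwise (G1) gives $\ell_\sigma[\alpha]^2\le C|\sigma|$.

Now let $\nu$ be a measure on $X_{n+k}$. Replace each edge of $G_0$ by a homotopic path in $X_n$ of $f^k_*\nu$-length at most $2\sqrt{H_n|\nu|}$. Lifting replaces every edge $e$ of $G_k$ by a homotopic path $\gamma_e$ in $X_{n+k}$. By (3), the weight $w(e)=\ell_\nu(\gamma_e)$ satisfies
$$\|w\|_2^2\le12H_n|\nu|.$$
Taking $\nu=\Gamma(u)$ proves (8).

If $\nu$ is admissible, $w$ gives length at least $1$ to edge paths of span at least $L$, and hence to all paths of span at least $10L$. Its pullback to $G_{k+j}$ is admissible. This proves the second inequality in (7).

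Finally, by lifting, every point of $X_{n+k}$ is joined to $V_k$ by a path of span at most $L$ and $\nu$-length at most $2\sqrt{H_n|\nu|}$. Between points of $V_k$, apply (4) to $w$ and replace each edge $e$ by $\gamma_e$. This gives $H_{n+k}\le C(1+h_k)H_n$. Taking $\nu=\Gamma(u)$ in the definition of $h_k$ shows $h_k\ge R_k\ge1/3$, which completes (7). ∎

### Consequences

For large $n$, the weight $w(e)=\operatorname{length}(e)$ is admissible on $G_n$. Thus $m_n\to0$ by (G5).

By (G3), an admissible measure gives every noncontractible loop length at least $c$. Apply this to $\partial F_n(p)$, with $p$ on a cycle of rate $\delta$. Cauchy–Schwarz gives $m_n\ge c\delta^{-n}$.

The sequences $Cm_{n-j}$ and $Ch_n$ are submultiplicative. Fekete's lemma therefore gives limits $\rho_-=\lim m_n^{-1/n}$ and $\rho_+=\lim h_n^{1/n}$, with
$$m_n\ge c\rho_-^{-n},\qquad h_n\ge c\rho_+^n,\qquad 1<\rho_-\le\delta.\tag{9}$$

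Fix $i$ with $\kappa^iL\le\operatorname{dist}_0(o,o')$. The pullback by $f^i$ of an admissible measure puts $o$ and $o'$ at distance at least $1$. Its distance function shows $R_{n+i}\ge c/m_n$. Since also $R_n\le h_n$,
$$\rho_-\le\rho\le\rho_+.$$

In an invariant tower, $M_n=r^{-n}M_0$ and $H_n=r^nH_0$. Then (6) and (7) give $m_n\asymp r^{-n}$, so $r=\rho_->1$. By (5) and (6), $h_n\asymp r^n$. **Thus any invariant form has $r=\rho\in(1,\delta]$, and its existence implies**
$$m_n\asymp\rho^{-n},\qquad h_n\asymp R_n\asymp\rho^n.\tag{Hom}$$

Put $\varepsilon_k=C\sup_{i\ge k}m_i$, which tends to $0$. In every tower,
$$H_n\le\varepsilon_kH_{n+k}.\tag{10}$$
For graphs this follows from $h_n\le C+Cm_kh_{n+k}$ and $1\le Cm_{n+k}h_{n+k}$. For invariant towers it follows from $r^{-k}=\rho_-^{-k}\le Cm_k$.

Finally, there are $\eta_k>0$ such that, for $n\ge k$ and $\alpha$ with ends in $X_n$,
$$|\alpha|\le\eta_k\quad\Longrightarrow\quad\ell_\nu[\alpha]^2\le H_{n-k}|\nu|\le\varepsilon_kH_n|\nu|.\tag{11}$$
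Indeed, by (G2) we may assume that $\alpha$ lies in $S_k$ and has $k$-length at most $L$. Apply the definition of $H_{n-k}$ to $f^k\alpha$ and $f^k_*\nu$, and lift using (3).

## 5. The main estimate

**Proposition 7.** There are $n_0,k_0,C$ such that, in every tower,
$$M_{n+k}\le C\delta^{-k}M_n+\frac{Cd^k}{H_n}\qquad(n\ge n_0,\ k\ge k_0).$$

We first find a measure of mass $C/H_n$ for which every short path follows the boundary of a face. Such paths are then handled using the local degrees.

**Lemma 8.** There is a measure $\nu$ on $X_n$ with $|\nu|\le C/H_n$ for which every nonperipheral loop has length at least $1$.

*Proof.* Let $t_n$ be the supremum, over full measures of mass one, of the infimal length of a nonperipheral loop. We must show $t_n\ge c\sqrt{H_n}$.

*Step 1: one short nonperipheral loop controls all loops.* Let $\nu$ be full, and let $K$ be the image of a nonperipheral loop of $\nu$-length $s$. Then $K$ separates any two points of $P$. Otherwise it would miss an arc joining them and would lie in a once-punctured disc.

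A Peano continuum separating two points contains a Jordan curve separating them. So $K$ contains a Jordan curve $c_1$ separating one puncture from the other two, and a Jordan curve $c_2$ separating those two.

If the curves meet in at most one point, join them by an arc in $K$, possibly trivial. Otherwise, some arc of $c_2$ is a crosscut of the twice-punctured side of $c_1$ separating its punctures. In either case $K$ contains an embedded figure-eight, eyeglass or theta graph with one puncture in each face. Each edge is an arc in $K$, so it has $\nu$-length at most $s$.

Every orientation-preserving homeomorphism of the sphere fixing $P$ pointwise is isotopic to the identity relative to $P$. So there are only finitely many isotopy classes of these graphs. Consequently, each loop of length $a$ in $S$ is freely homotopic to a loop in $K$ of $\nu$-length at most $C(1+a)s$.

*Step 2: from loops to paths.* Let $\alpha$ have ends in $X_n$, and let $x,y$ be the ends of a lift. Choose $g$ for $x,y$ as in (G3). Represent its conjugacy class by a loop from Step 1. The $g$-invariant lift of this loop contains a point $x'$ within $2b$ of $x$, and then $gx'$ is within $3b$ of $y$.

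Travel from $x$ to $x'$, follow one period to $gx'$, and travel to $y$. The first and last parts have span at most $L$. Thus, for full $\nu$ and hence for all $\nu$,
$$\ell_\nu[\alpha]\le\big(2\sqrt{H_n}+C(1+|\alpha|)t_n\big)\sqrt{|\nu|}.\tag{12}$$
The coefficient of $\sqrt{H_n}$ here does not depend on $|\alpha|$.

*Step 3: renormalization.* Take a measure on $X_{n+k}$ and a path of span at most $L$ with ends in $X_{n+k}$. Move the path into $S_k$ by (G2), push both forward by $f^k$, apply (12), and lift. This gives
$$\sqrt{H_{n+k}}\le2\sqrt{H_n}+C_kt_n.$$
Fix $k$ with $\varepsilon_k\le1/9$. By (10), the left side is at least $3\sqrt{H_n}$. ∎

**Lemma 9.** There are $n_0,L'$ with the following property. If $n\ge n_0$ and $\nu$ is as in Lemma 8, then each lift to $\tilde S$ of a path $\gamma$ in $X_n$ with $\ell_\nu(\gamma)\le1/10$ lies within $L'$ of a single peripheral axis.

*Proof.* By (11), there are $\eta$ and $n_0$ such that $|\alpha|\le\eta$ implies $\ell_\nu[\alpha]<1/10$. Let $\tilde\gamma$ be a lift with initial point $x$, and put
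$$Z=\{g:\operatorname{dist}(\tilde\gamma,g\tilde\gamma)\le\eta\}.$$
This set is symmetric and contains $1$. For $g\in Z$, the points $x$ and $gx$ are joined over $X_n$ by a path of $\nu$-length at most $3/10$. So every product of two elements of $Z$ is peripheral. By (G4), $Z$ lies in the stabilizer $\Pi_0$ of one peripheral axis $A$.

We claim that $\tilde\gamma$ comes within bounded distance of $A$. If $Z=\{1\}$, simply choose $A$ near $x$. Otherwise take $1\ne g\in Z$. There is a path from $x$ to $gx$ within $\eta$ of $\tilde\gamma\cup g\tilde\gamma$, and (G3) gives the claim.

Consider the image of $\tilde\gamma$ in $\tilde S/\Pi_0$. By the definition of $Z$, two of its points are $\eta$-close whenever their projections to $S$ are. So it is covered by boundedly many balls of radius $\eta$. Being connected, it has bounded diameter. Since $A$ is $\Pi_0$-invariant, the lemma follows. ∎

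*Proof of Proposition 7.* Take $\nu$ from Lemma 8 and an admissible $\nu'$ on $X_n$ with $|\nu'|\le2M_n$. For $p\in P$, put $q_p=\deg_pf^k\ge c\delta^k$. Let $N_p$ be the $\operatorname{dist}_k$-neighbourhood of $\partial F_k(p)$ of radius $L'+1$. It is covered by $2q_p$ balls of bounded radius, so $f^{k*}\nu'(N_p)\le Cq_pM_n$. Hence, for a fixed $C_3$,
$$\omega=100f^{k*}\nu+C_3\sum_{p\in P}q_p^{-2}\,1_{N_p}f^{k*}\nu'$$
has the mass required by the proposition. We show that it is admissible when $C_3$ and $k$ are large.

Let $\gamma$ be a path in $X_{n+k}$ with $|\gamma|\ge L$. If $\ell_\nu(f^k\gamma)\ge1/10$, then $\ell_\omega(\gamma)\ge1$.

Otherwise a lift of $f^k\gamma$ lies within $L'$ of a peripheral axis. The covering $\tilde S\to S_k$ that takes this lift to $\gamma$ takes the axis onto some $\partial F_k(v)$. So $\gamma$ lies within $\operatorname{dist}_k$-distance $L'$ of $\partial F_k(v)$. It is homotopic to a monotone path $\beta$ along that curve, preceded and followed by paths of $k$-length at most $L'$.

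If $\kappa^kL'\le1$, then $|\beta|\ge L-2>b$. By Lemma 3, $v\in P$ and $\beta$ makes a full turn. The corresponding segment of the axis has at least $2q_v$ edges, so $|f^k\gamma|\ge cq_v-C$. For large $k$, (4) gives $\ell_{\nu'}(f^k\gamma)\ge c'q_v$. Since $\gamma\subset N_v$, taking $C_3=c'^{-2}$ gives $\ell_\omega(\gamma)\ge1$. ∎

## 6. Proof of Theorem 1(a) and (b)

### The inequality $\rho<\delta$ implies (Hom)

Choose $s$ with $\rho_-<s<\delta$. By Proposition 7, there are $k$ and $A$ such that
$$m_{n+k}\le s^{-k}m_n\quad\text{for all }n\ge n_0\text{ outside }Q=\{n:m_nh_n\le A\}.$$
For every $n$ we have $m_{n+k}\le d^km_n$. If $Q$ had density zero, these inequalities would give $\rho_-\ge s$. So $Q$ has positive upper density.

It follows that $Q-Q$ has bounded gaps. Indeed, a maximal family of disjoint translates of $Q$ is finite, and every translate meets one of its members.

For $n\in Q$, (9) and $\rho_+\ge\rho_-$ give $m_n\le C\rho_-^{-n}$ and $h_n\le C\rho_-^n$. By (6), $h_i\le C\rho_-^i$ for all nonnegative $i\in Q-Q$. Since $h_{i+1}\le Ch_i$, this holds for all $i$.

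Given $i$, choose $n$ with $n+i\in Q$. Then (7) gives $m_{i+j}\le Ch_nm_{n+i}\le C\rho_-^{-i}$. Together with the lower bounds and the bounds on $R_n$ in Section 4, this proves $\rho=\rho_-$ and (Hom).

### (Hom) implies existence

Let $\mathcal F=\{u\in C(J):\|u\|<\infty\}$. Fix a Banach limit and define
$$\mathcal E(u)=\operatorname*{LIM}_n\ \rho^nE_n(u).$$
Applying (8) to linear interpolations gives
$$\rho^kE_k(u)\le C\rho^NE_N(u)\qquad(k\le N).\tag{13}$$
Thus $\mathcal E(u)\asymp\|u\|^2$. The functional $\mathcal E$ is quadratic and Markov, and its kernel is the constants. It is local because the edges shrink.

If $u$ is supported in an open set where $f$ is injective, then $E_{n+1}(u)=E_n(f_*u)$ for large $n$. So $\mathcal E$ is invariant with factor $\rho$.

For $x\in J$ choose $x_i\in V_i$ with $\operatorname{dist}_i(x,x_i)\le L$, taking $x_i=x$ when possible. By (G1), $x_i$ and $x_{i+1}$ are joined by boundedly many edges of $G_{i+1}$. Therefore
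$$\operatorname{dist}_n(x,y)\le L\quad\Longrightarrow\quad|u(x)-u(y)|\le C\sum_{i>n}E_i(u)^{1/2}\le C\rho^{-n/2}\|u\|.\tag{14}$$
This proves equicontinuity. Completeness follows because a normalized Cauchy sequence converges uniformly and $\|\cdot\|$ is lower semicontinuous. The same estimate shows that a function on $\bigcup V_n$ with $\|u\|<\infty$ extends to an element of $\mathcal F$.

It remains to prove density. Pulling back admissible measures gives, for each $\theta>0$ and all large $n$, a measure $\nu_{\theta,n}$ on $G_n$ with
$$|\nu_{\theta,n}|\le C_\theta\rho^{-n},\qquad \ell_{\nu_{\theta,n}}(\gamma)\ge1\ \text{ whenever }|\gamma|\ge\theta.\tag{15}$$
Given $x\ne y$ in $J$, take $\theta=\operatorname{dist}_0(x,y)/3$. Let $u_n$ be the $\nu_{\theta,n}$-distance in $G_n$ from the $\theta$-ball about $x$, truncated at $1$. It equals $0$ on that ball and $1$ on the $\theta$-ball about $y$, and $\rho^nE_n(u_n)\le C_\theta$.

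By (13), a subsequential pointwise limit on $\bigcup V_n$ has finite norm. Its extension separates $x$ and $y$. Since $\mathcal F$ is an algebra, it is dense by Stone–Weierstrass.

### The domain

We claim that every invariant form satisfies
$$cH_0^{-1}\|u\|^2\le\mathcal E(u)\le CM_0\|u\|^2\qquad(u\in C(J)),\tag{16}$$
where $\mathcal E=\infty$ outside its domain. The left inequality is (8) with $n=0$.

For the right one, suppose $\|u\|<\infty$. Let $\sigma$ be the energy measure of the linear interpolation of $u$ on $G_k$. Apply Lemma 5 with $n=0$, and make $\sigma'$ full by adding mass $o(\rho^{-k})$.

A path between $a,a'\in V_k$ either satisfies the hypothesis of Lemma 5 or has span at most $\kappa^kL$. By uniform continuity of $u$,
$$|u(a)-u(a')|\le D_{\sigma'}(a,a')+o(1),$$
uniformly in $a,a'$. Thus $u_k=\min_{a\in V_k}\big(u(a)+D_{\sigma'}(a,\cdot)\big)$ differs from $u$ by $o(1)$ on $V_k$. By Lemma 4,
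$$\mathcal E(u_k)\le\rho^k|\sigma'|\le CM_0\|u\|^2+o(1).$$
The $u_k$ are equicontinuous, so they converge uniformly to $u$. Lower semicontinuity proves (16).

### Uniqueness

Suppose $\rho<\delta$. For an invariant tower, Proposition 7 reads
$$\rho^{-k}\le C\delta^{-k}+\frac{Cd^k}{M_0H_0}.$$
A fixed large $k$ gives $M_0H_0\le C$, uniformly over all invariant forms. By (16), there is $C_4$ such that any two invariant forms satisfy
$$\sup\mathcal E'/\mathcal E\le C_4\inf\mathcal E'/\mathcal E,\tag{17}$$
where the extrema are over nonconstant functions in their common domain.

Let $s=\inf\mathcal E'/\mathcal E$ and $\mathcal E''=\mathcal E'-(s-\varepsilon)\mathcal E$, with $\varepsilon>0$. This quadratic form is local, invariant and comparable to $\mathcal E$.

It is also Markov. Write $u=\bar u+(u-1)^+-u^-$. By (1), the three terms have mutually singular energy measures for each of $\mathcal E$ and $\mathcal E'$. They are therefore orthogonal for both forms, and hence for $\mathcal E''$. It follows that $\mathcal E''(\bar u)\le\mathcal E''(u)$.

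Applying (17) to $\mathcal E''$ and $\mathcal E$ gives $\sup\mathcal E'/\mathcal E-s+\varepsilon\le C_4\varepsilon$. Letting $\varepsilon\to0$ proves $\mathcal E'=s\mathcal E$. This completes (a).

### The spectrum

The measure of maximal entropy $\mu$ has full support and satisfies $\int u\,d\mu=d^{-n}\int f^n_*u\,d\mu$. Equicontinuity implies that the spectrum is discrete. List it as $\Lambda_1\le\Lambda_2\le\cdots$.

Suppose $u$ vanishes on $V_n$, which has $2d^n$ points. Apply (3), with the $\mathcal E_n$-energy measure of $u$, to paths from $o$ to $x\in J$. This gives
$$\sum_{f^n(y)=x}u(y)^2\le H_0\rho^{-n}\mathcal E(u).$$
Integration and the min–max principle give $\Lambda_{2d^n+1}\ge(d\rho)^n/H_0$.

Conversely, fix a nonzero $\phi\in\mathcal F$ supported in a small disc in $S$. Its $d^n$ lifts have disjoint supports. Each has energy $\rho^n\mathcal E(\phi)$ and squared $L^2$-norm $d^{-n}\int\phi^2d\mu$. Hence $\Lambda_{d^n}=O((d\rho)^n)$. This completes (b). ∎

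## 7. Proof of Theorem 1(c)

Suppose $J$ is a carpet. Then the $\overline{U_v}$ are disjoint Jordan discs whose diameters tend to zero [Wh]. We begin with two estimates.

Let $B$ be a Jordan disc with boundary in $\operatorname{int}S$ and $B\cap P=\{p\}$. If $f^n(v)=p$, then
$$\text{the component of }f^{-n}(B)\text{ containing }v\text{ lies within }C_B\kappa^n\text{ of }U_v.\tag{18}$$
To see this, enlarge $B$ slightly to a smooth disc, join its points to the removed disc about $p$ by paths of bounded length, and lift.

Next, every weight $w$ on $G_n$ satisfies, for $0\le k\le n$,
$$\sum_{v\in P_n\setminus P_k}\operatorname{diam}F_n(v)\cdot w(\partial F_n(v))\le C\Delta^{(n-k)/2}\|w\|_2.\tag{19}$$
Indeed, if $v\in P_{i+1}\setminus P_i$, then $f^i$ is unramified at $v$, so $\deg_vf^n\le C\Delta^{n-i}$. The point $f^i(v)$ lies in the finite set $P_1\setminus P$. By Lemma 3, $\partial F_{n-i}(f^iv)$ lifts to a closed curve in a fixed compact subset of $\mathbb H$. So (G5) gives
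$$\sum_{v\in P_{i+1}\setminus P_i}(\operatorname{diam}F_n(v))^2\le C.$$
Each edge borders two faces, so Cauchy–Schwarz and summation over $i\ge k$ give (19).

**Lemma 10.** Let $s=\Delta$, or let $s=\rho$ and assume (Hom). Fix $v\in\bigcup P_k$ with $\deg_vf^i=O(s^i)$, and fix $\varepsilon>0$. For all large $n$ and every weight $w$ on $G_n$, there is a simple cycle of $w$-length at most $\varepsilon s^{n/2}\|w\|_2$ bounding a disc that contains $v$ and lies within $\varepsilon$ of $U_v$.

*Proof.* Collapse each $\overline{U_z}$ to a point. By Moore's theorem the quotient is a sphere, and the collapsed points are countable. So for each $p\in P$ there is a Jordan curve $K_p\subset J$ that separates $p$ from the other two punctures and misses every $\overline{U_z}$. Thicken it to a closed annulus $A_p\subset\operatorname{int}S$ missing $\overline{U_p}$. Choose $\theta>0$ so that $A_p$ contains the $3\theta$-neighbourhood of $K_p$.

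*Claim.* For large $n$ and every $w$, some simple cycle of $G_n$ goes around $A_p$, stays inside it, and has $w$-length at most $Cs^{n/2}\|w\|_2$.

First suppose $s=\rho$ and (Hom) holds. Normalize $\|w\|_2^2=\rho^{-n}$ and put $\nu=w^2dx+\nu_{\theta,n}$. By (11), there is a fixed $\eta\in(0,\theta)$ such that $\eta$-close points of $G_n$ are joined by a path of $\nu$-length less than $1$. By (15), this path stays within $\theta$ of its starting point. Follow $K_p$ by a closed chain of boundedly many such paths, and extract a simple cycle going around $A_p$.

Now suppose $s=\Delta$. We use averaging in the manner of transboundary extremal length [Sc]. Take a thin annulus within $\theta$ of $K_p$, at positive distance from the finitely many $U_z$ for which $z\in P$ or $\operatorname{diam}U_z\ge\theta/2$. By (18), for large $n$ each face meeting this annulus lies in $A_p$ and contains no point of $P$.

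Foliate a compact subannulus smoothly by loops. A random leaf meets a face $F$ with probability at most $C\operatorname{diam}F$. By (19) with $k=0$, the faces meeting some leaf have total $w$-perimeter at most $C\Delta^{n/2}\|w\|_2$. Pushing that leaf onto their boundaries proves the claim.

For large $i$, let $A^i$ be the component of $f^{-i}(A_{f^i(v)})$ surrounding $v$. It covers its image with degree $q=\deg_vf^i$. Define a weight on $G_{n-i}$ by
$$w'(e)^2=\sum_{\tilde e\subset A^i,\ f^i\tilde e=e}w(\tilde e)^2.$$
Apply the claim to $w'$ and take the preimage of the resulting cycle in $A^i$. By Cauchy–Schwarz, its $w$-length is at most
$$C\sqrt q\,s^{(n-i)/2}\|w'\|_2\le C_vs^{n/2}\|w|_{A^i}\|_2.$$

The compact annuli $A^i$ miss $\overline{U_v}$ and approach it by (18). So for any $N$ we can fix $N$ disjoint ones whose enclosed discs lie within $\varepsilon$ of $U_v$. One of them has $\|w|_{A^i}\|_2\le N^{-1/2}\|w\|_2$. Take $N$ large, and then $n$ large. ∎

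**Necessity of $\rho<\delta$.** If an invariant form exists, then (Hom) holds and $\rho\le\delta$. Suppose $\rho=\delta$. Apply Lemma 10 with $s=\rho$, a point on a cycle of rate $\delta$, and the weight of an admissible measure of mass at most $C\rho^{-n}$. We obtain a noncontractible loop of length at most $C\varepsilon$. For small $\varepsilon$ this contradicts the lower bound $c$ from Section 4. Sufficiency is part (a).

**The inequality $\rho<\Delta$.** Fix $k$ and then a small $\varepsilon$. Let $n$ be large and let $w$ be a weight on $G_n$. Lemma 10 gives disjoint discs $B_v$, for $v\in P_k$, each of $w$-perimeter at most $\varepsilon\Delta^{n/2}\|w\|_2$. These discs and the faces outside them tile the sphere.

For $t$ in a small fixed interval, the segment $[0,1]+it$ joins $B_0$ to $B_1$. Averaging in $t$ and using (19), we find a segment such that the tiles meeting it have total $w$-perimeter at most
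$$\big(\varepsilon\,\#P_k+C\Delta^{-k/2}\big)\Delta^{n/2}\|w\|_2.$$
Their boundaries form a connected graph containing $\partial B_0$ and $\partial B_1$. By (G4), it carries a nonperipheral loop of at most four times this length.

Take $w$ to be the weight of the measure in Lemma 8. Then
$$\limsup_n\ h_n^{1/2}\Delta^{-n/2}\le C\big(\varepsilon\,\#P_k+\Delta^{-k/2}\big).$$
Let $\varepsilon\to0$ and then $k\to\infty$. This gives $h_n=o(\Delta^n)$. Since $h_n\ge c\rho^n$ by (9), we conclude that $\rho<\Delta$. Theorem 1 and Corollary 2 are proved. ∎

## 8. Examples

There are six isotopy classes of essential arcs with ends in $P$. They are represented by the three edges of $\hat{\mathbb R}$ and by three loops, each based at a point of $P$ and crossing the opposite edge once. We use a special case of Pilgrim's carpet criterion [Pi].

**Lemma 11.** If $J$ is not a carpet, there is an infinite sequence of essential arcs with periodic endpoints in $P$, each a lift of the next.

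*Proof.* By Whyburn's characterization [Wh], two distinct internal rays land at the same point. Let $\alpha$ be their union. Since $f$ is locally injective near $J$, each $f^n\alpha$ also consists of two distinct rays. For large $n$ its ends are periodic points of $P$.

If $f^n\alpha$ is inessential, it bounds a disc missing $P$, and $\alpha$ bounds a lift of that disc. Both sides of $\alpha$ then meet $J$. But every sufficiently high iterate of an open set meeting $J$ covers each nonexceptional point of $P$, and there are at most two exceptional points. So $f^n\alpha$ is essential for all large $n$. ∎

An isotopy of an arc does not change the endpoints of its lifts, so it suffices to test the six standard arcs.

**Example 1: explicit formulas.** For $k\ge2$, let
$$f_k(z)=-\frac{(z^k-1)^2}{4z^k}.$$
Its critical values are $0,1,\infty$, and $1\mapsto0\mapsto\infty\mapsto\infty$. The only essential arc with periodic ends is the line $\operatorname{Re}z=1/2$. Its lifts are the rays $z^k\in i\mathbb R$, which join $0$ to $\infty$. So $J(f_k)$ is a carpet. By Corollary 2 it has a unique invariant form up to a scalar, and $1<\rho<k$.

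**Example 2: the map $g(z)=z^2-1/(16z^2)$.** Its Julia set is a carpet [BDLSS]. Put $\varphi(z)=-4z^2$ and $\psi(z)=(z^{-1}-z)/4$. Then $g=\psi\circ\varphi$ and $f_2=\varphi\circ\psi$. These maps restrict to unbranched double covers between $J(g)$ and $J(f_2)$.

Forms pull back under such covers by locally transplanting domains and energy measures. Equicontinuity follows from Lemma 4(3), and the other axioms follow by partitions of unity. Invariance under a map $h$ means $\mathcal E=r\,h^*\mathcal E$. So $\varphi^*$ and $\psi^*$ exchange the invariant forms of $f_2$ and $g$, and are mutually inverse up to scalars. Hence $J(g)$ also has a unique invariant form up to a scalar.

**Example 3: arbitrary polyhedra.** Take the barycentric subdivision of a convex polyhedron. By the Riemann existence theorem it is $f^{-1}(\hat{\mathbb R})$ for a rational map sending vertices, edge midpoints and face centres to $0$, $1$ and $\infty$ respectively. All these points are critical. Mark any three of them as $0,1,\infty$ in the domain. Then $f$ is a hyperbolic Belyi map.

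Lifts of the three edge arcs join adjacent vertices of the subdivision. Lifts of the three loops join the opposite vertices of adjacent triangles, so they are not loops. By Lemma 11, $J$ is a carpet whenever the marked points are pairwise nonadjacent in the subdivision.

If we mark three vertices of the original polyhedron, they are nonadjacent and all map to $0$. So Corollary 2 applies. The polyhedron need not have any symmetry.

**Example 4: a carpet with no invariant form.** Apply Example 3 to a decagonal prism capped by a pyramid. Mark the apex as $0$, the midpoint of a vertical edge as $1$, and the centre of the bottom face as $\infty$. These points are fixed and pairwise nonadjacent. So $J$ is a carpet and $\delta=\deg_1f=2$.

Let $I=[-\infty,0]$. The graph $f^{-1}(I)$ contains ten edge-disjoint paths of five edges from $0$ to $\infty$, each of the form
$$\text{apex},\ \text{triangular face},\ \text{upper vertex},\ \text{side face},\ \text{lower vertex},\ \text{bottom face}.$$
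Every simple path from $0$ to $\infty$ in $f^{-n}(I)$ misses $1$, so it is isotopic to $I$ relative to $P$. Its preimage therefore contains ten edge-disjoint such paths, each with five times as many edges. By induction, $f^{-n}(I)$ contains $10^n$ edge-disjoint paths from $0$ to $\infty$, each with $5^n$ edges.

Give weight $1$ to the edges of $G_n$ dual to these paths, and weight $0$ to the rest. Then $\|w\|_2^2=50^n$. Every loop in $G_n$ homotopic to $\partial F_0(0)$ crosses all the paths, so it has $w$-length at least $10^n$. By (4),
$$h_n\ge c\,\frac{100^n}{50^n}=c\,2^n.$$
An invariant form would give $h_n\asymp\rho^n$ by (Hom), with $\rho<2$ by Theorem 1(c). So none exists.
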